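\documentclass[11pt, twoside]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{fact}[theor]{Fact}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}

\newcommand{\acl}{\mathrm{acl}}
\newcommand{\dcl}{\mathrm{dcl}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\es}{\emptyset}
\newcommand{\meq}{^{\mathrm{eq}}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mbP}{\mathbf{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ind}{\mathrel{\perp\!\!\!\perp}}
\newcommand{\nind}{\mathrel{\not\!\perp\!\!\!\perp}}

\title[On pseudoplanes and dependence]
{On pseudoplanes and dependence \\ in homogeneous structures}
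\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mcM$ be homogeneous in a finite relational vocabulary of any arity.
We prove that no pseudoplane is interpretable in $\mcM$. In fact, every graph which is interpretable in $\mcM$
and has only vertices of infinite degree contains an infinite complete bipartite graph.
Nothing is assumed about the constraints of $\mcM$ or about its place in classification theory.
We also prove that every rosy structure which is interpretable in $\mcM$ has finite rank, with an optimal bound,
that its dependence is trivial, and that its independence relation is algebraic independence.
For simple structures this gives a new proof, and a strengthening, of the theorem of Baldwin, Freitag and Mutchnik
which settled Koponen's conjecture.
Both results rest on a bound on the dimension of the ``grids'' that a sort of $\mcM\meq$ can contain.

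\noindent
{\em Keywords}: model theory, homogeneous structure, pseudoplane, simple theory, rosy theory, trivial dependence.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
In this article a {\em homogeneous} structure is a countably infinite structure, with a finite relational vocabulary,
in which all finite partial isomorphisms extend to automorphisms. See \cite{Mac11} for a survey.
In such a structure the type of a tuple is determined by the types of its subtuples of some fixed length,
and one expects this to leave no room for nontrivial geometry. An early confirmation is Macpherson's theorem
that no infinite group is interpretable in a homogeneous structure \cite{Mac91}.

Most later results in this direction assume a good notion of independence.
Koponen proved that binary simple homogeneous structures are supersimple with finite SU-rank \cite{Kop16}.
In \cite[Theorem~4.1]{Kop18} she obtained the same conclusion for ternary simple homogeneous structures with finitely many constraints,
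together with a bounded form of triviality of dependence, which she improved to triviality in \cite{Kop19}.
Baldwin, Freitag and Mutchnik \cite{BFM} then proved her conjecture that every simple homogeneous structure
is supersimple with finite SU-rank, and showed that it is 1-based.
Their proof uses results of Toma\v{s}i\'{c} and Wagner \cite{TW} which come from the group configuration theorem.
Outside of simplicity, Onshuus and Simon \cite{OS} proved that rosy homogeneous structures have finite thorn-rank.
Under the further assumption of NIP they also obtained coordinatization, modularity and triviality.

For stable structures, being 1-based amounts to the absence of type-definable pseudoplanes.
A {\em pseudoplane} is a bipartite graph in which every vertex has infinite degree and any two vertices have only finitely
many common neighbours. This notion makes sense in any structure, so one can ask whether
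simplicity is needed at all: can a homogeneous structure interpret a pseudoplane?
The question goes back to Macpherson \cite{Mac91} and to Thomas \cite{Tho}, who excluded binary homogeneous pseudoplanes.
Evans, Hubi\v{c}ka and Ne\v{s}et\v{r}il \cite[Section~7]{EHN} record the existence of homogeneous pseudoplanes as open.
They also ask whether a homogeneous structure can interpret a sparse graph with all degrees infinite
\cite[Question~7.2]{EHN}, since such a structure would have no $\omega$-categorical Ramsey expansion.

Our first main result (Theorem~\ref{no pseudoplane}) answers these questions negatively.
It says that a graph which is interpretable in a homogeneous structure, and has only vertices of infinite degree, contains $K_{\omega,\omega}$.

Our second main result (Theorem~\ref{rosy}) concerns any rosy structure $\mcN$ which is interpretable in a homogeneous structure.
It says that the rank of $\mcN$ is less than the number of its 2-types, that dependence is trivial, and that
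independence is algebraic independence in $\mcN\meq$.
Compared with \cite{Kop18} there is no restriction on the arity or on the constraints. Compared with \cite{BFM},
simplicity is weakened to rosiness, and compared with \cite{OS}, NIP is not needed.
Moreover, $\mcN$ itself need not be homogeneous. The rank bound is attained, and rosiness is necessary for the conclusion.
The same method shows, without rosiness, that algebraic closure is trivial whenever it has the exchange property
(Corollary~\ref{pregeometry}).

Section~\ref{Grids} contains the common tool, Theorem~\ref{no grids}: a fixed sort cannot contain ``grids'' of arbitrarily large dimension.
Section~\ref{Pseudoplanes} builds grids of all dimensions from a pseudoplane, and Section~\ref{Rosy} builds them from nontrivial dependence.
Section~\ref{Examples} has examples which delimit the results, and Section~\ref{Problems} states what is left open.

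\section{Preliminaries}

\subsection{Notation and general concepts}

We fix a homogeneous structure $\mcM$ and a number $k \geq 2$ which bounds the arities of its relation symbols.
Then the type of a real tuple is determined by the types of its subtuples of length $k$. Hence there is a constant $\gamma$ such that
\begin{equation}\label{few types}
|S_m(\es)| \leq 2^{\gamma m^k} \quad \text{for all } m,
\end{equation}
where $S_m(\es)$ is the set of complete types of real $m$-tuples.

We work in a large saturated model of $Th(\mcM\meq)$. Elements may be imaginary, a finite tuple counts as an element,
and $\acl$ includes imaginaries. We write $a \equiv_A b$, and call $a$ and $b$ {\em conjugate over $A$}, if $\tp(a/A) = \tp(b/A)$.
Juxtaposition denotes union or concatenation, and $[n] = \{1, \ldots, n\}$.
Interpretations may use finitely many parameters. Graphs are nonempty, and subgraphs need not be induced.

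The first two parts of the next fact come from $\omega$-categoricity, and the third from Neumann's lemma and compactness; see \cite{Hod}.

\begin{fact}\label{basic}
Let $X$ be a sort.
\begin{itemize}
\item[(i)] If $A$ is finite, then there are finitely many types over $A$ in $X$, and every $A$-invariant subset of $X$ is $A$-definable.
\item[(ii)] If $A$ is finite, then $|\acl(A) \cap X|$ has a finite bound which depends only on $X$ and on the number and the sorts of the elements of $A$.
\item[(iii)] For all small sets $A, B, C$ there is an automorphism $\sigma$ which fixes $\acl(A)$ pointwise and satisfies
$\sigma(B) \cap C \subseteq \acl(A)$.
\end{itemize}
\end{fact}

\subsection{Indiscernible arrays}

An {\em $n$-array} is a family $(b_\eta : \eta \in \Q^n)$ of elements of one sort.
The {\em pattern} of $\eta_1, \ldots, \eta_l \in \Q^n$ is the word of length $n$ whose $i$th letter is the order type
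of $(\eta_1(i), \ldots, \eta_l(i))$, that is, its quantifier-free type in $(\Q,<)$.
The array is {\em $A$-indiscernible} if $\tp(b_{\eta_1}, \ldots, b_{\eta_l}/A)$ depends only on the pattern of $\eta_1, \ldots, \eta_l$.
The product Ramsey theorem \cite{GRS} and compactness give the following.

\begin{fact}\label{extraction}
For every finite $A$ and every $n$-array $(b_\eta)$ there is an $A$-indiscernible $n$-array $(b'_\eta)$ such that,
for all $\eta_1, \ldots, \eta_l$, there are $\zeta_1, \ldots, \zeta_l$ with the same pattern and
$b'_{\eta_1} \ldots b'_{\eta_l} \equiv_A b_{\zeta_1} \ldots b_{\zeta_l}$.
\end{fact}

\noindent
We say that $(b'_\eta)$ is {\em extracted} from $(b_\eta)$ over $A$.
For sequences, the next observation is used in \cite{Kop18} and is central in \cite{BFM}.

\begin{lem}\label{few arrays}
For every finite $A$, every sort $X$ and every $n$, the $A$-indiscernible $n$-arrays in $X$ realize only finitely many types over $A$.
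\end{lem}

\begin{proof}
Fix a real tuple $\bar{a}$ with $A \subseteq \dcl(\bar{a})$. Given an $A$-indiscernible array in $X$, represent its entries by real tuples,
of a length that depends only on $X$, and extract an array of real tuples over $\bar{a}$.
The result represents an array with the same type over $A$ as the given one.
Its type over $\bar{a}$ is determined by the types over $\bar{a}$ of $k$ entries at a time,
and hence by a function from a finite set of patterns to a finite set of types.
\end{proof}

\subsection{Thorn-forking}

This subsection is only needed in Section~\ref{Rosy}.
A formula $\varphi(x,d)$ {\em strongly divides} over $B$ if $d \notin \acl(B)$ and $\{\varphi(x,d') : d' \equiv_B d\}$ is $l$-inconsistent for some $l$.
In that case $d \in \acl(Bb)$ whenever $\varphi(b,d)$ holds.
The formula {\em thorn-divides} over $C$ if it strongly divides over $Cc$ for some $c$.
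A type {\em thorn-forks} over $C$ if it implies a finite disjunction of formulas which thorn-divide over $C$.
We write $a \ind_C B$ if $\tp(a/BC)$ does not thorn-fork over $C$, and we let $\rk$ be the foundation rank of thorn-forking.
A theory is {\em rosy} if $\ind$ has local character, imaginaries included.

\begin{fact}\label{thorn} {\rm (\cite{Ons}; see also \cite{Adl, EO})}
In a rosy theory:
\begin{itemize}
\item[(i)] $\ind$ is invariant, symmetric, monotone and transitive, and has finite character and the extension property.
It is unaffected by taking algebraic closures, and $a \ind_C a$ if and only if $a \in \acl(C)$.
If $\tp(a/BC)$ is finitely satisfiable in $C$, then $a \ind_C B$.
\item[(ii)] There is a family of invariant local ranks which do not increase under extension of types,
such that an extension is a thorn-forking extension if and only if one of these ranks drops.
\item[(iii)] If all types have finite rank, then $\rk(ab/C) = \rk(a/Cb) + \rk(b/C)$.
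\end{itemize}
Simple theories are rosy, and in a supersimple theory thorn-forking coincides with forking.
\end{fact}

\section{Grids}\label{Grids}

\begin{defin}\label{grid}
An {\em $n$-grid} is an $n$-array $(v_\eta)$ of pairwise distinct elements for which there are elements
$a_{i,q}$ ($i \in [n]$, $q \in \Q$), from finitely many sorts, such that
\[
v_\eta \in \acl(a_{1,\eta(1)}, \ldots, a_{n,\eta(n)}) \quad \text{for all } \eta \in \Q^n.
\]
\end{defin}

\noindent
The $a_{i,q}$ can always be taken to be real tuples of a common length, and a fixed finite set of parameters can be included in them.
If we extract an array from $(v_\eta, a_{1,\eta(1)}, \ldots, a_{n,\eta(n)})$, possibly with further components, then the first components again form a grid.
A sort which contains an $n$-grid contains an $n'$-grid for every $1 \leq n' \leq n$.

\begin{theor}\label{no grids}
For every sort $X$ of $\mcM\meq$ there is $n$ such that $X$ contains no $n$-grid.
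\end{theor}

\noindent
As in \cite{Mac91}, a Ramsey theorem is used to find configurations that relations of arity $k$ cannot tell apart.
Here one configuration will be algebraically independent and the other will be algebraic over few elements.
The next lemma shows that these properties together force many types.

\begin{lem}\label{counting}
Let $\bar{a}$ be a real $m$-tuple and let $V$ be a finite subset of a sort $X$.
Suppose that every $v \in V$ has at most $c$ conjugates over $\bar{a}$ and satisfies $v \notin \acl(V \setminus \{v\})$.
Then $|S_{2m}(\es)| \geq 2^t$, where $t = \lfloor |V|/(2c) \rfloor$.
\end{lem}

\begin{proof}
We may assume that $t > 0$. Let $F = \acl(\bar{a}) \cap X$.
For every $U \subseteq V$ with $|U| = t$, Fact~\ref{basic}~(iii) gives a conjugate $\bar{a}_U$ of $\bar{a}$ over $\acl(U)$ such that
\[
\acl(\bar{a}_U) \cap F = \acl(U) \cap X.
\]
Suppose that $\bar{a}\bar{a}_U \equiv \bar{a}\bar{a}_{U'}$, witnessed by an automorphism $\sigma$.
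Then $\sigma(F) = F$, so $\acl(\sigma(U)) \cap X = \acl(U') \cap X$. By the assumption on $V$ we get $U' = V \cap \acl(\sigma(U))$.
Since $\sigma$ fixes $\bar{a}$, there are at most $c^t$ possibilities for $\sigma(U)$ when $U$ is given.
So each type is realized by $\bar{a}\bar{a}_U$ for at most $c^t$ sets $U$.
The number of sets $U$ is $\binom{|V|}{t} \geq (|V|/t)^t \geq (2c)^t$.
\end{proof}

\noindent
A surjection $f : [n] \to [j]$ is {\em rigid} if $\min f^{-1}(1) < \ldots < \min f^{-1}(j)$.

\begin{fact}\label{dual Ramsey} {\rm (Graham and Rothschild \cite{GR})}
For all $j \leq s$ and $r$ there is $n$ with the following property. For every colouring of the rigid surjections $[n] \to [j]$ with $r$ colours
there is a rigid surjection $g : [n] \to [s]$ such that $f \circ g$ has the same colour for all rigid surjections $f : [s] \to [j]$.
\end{fact}

\begin{lem}\label{words}
For every finite alphabet $\Pi$ and all $s$ and $r$ there is $n$ with the following property.
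For every colouring $\chi$ of $\Pi^n$ with $r$ colours there is a surjection $g : [n] \to [s]$ such that, for $w \in \Pi^s$,
the colour $\chi(w \circ g)$ depends only on the list of distinct letters of $w$ in order of first occurrence.
\end{lem}

\begin{proof}
Every $w \in \Pi^s$ equals $\iota \circ f$, where $f : [s] \to [j]$ is a rigid surjection and the injection $\iota : [j] \to \Pi$ is the list in question.
Colour a rigid surjection $f' : [n] \to [j]$ by the function $\iota \mapsto \chi(\iota \circ f')$. The number of colours does not depend on $n$.
A composition of rigid surjections is rigid, so we can apply Fact~\ref{dual Ramsey} once for every $j \leq \min(s,|\Pi|)$.
\end{proof}

\subsection{Proof of Theorem~\ref{no grids}}

Let the elements of $X$ be represented by real $l$-tuples. Put $d = k^2$ and $s = \binom{d}{k-1} + 1$.
Let $\Pi$ be the set of order types of $k$-tuples of rationals, and let $n$ be given by Lemma~\ref{words} for $\Pi$, $s$ and $r = |S_{kl}(\es)|$.

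Suppose that $(v_\eta)$ is an $n$-grid in $X$, witnessed by real $m$-tuples $a_{i,q}$.
Let $u_\eta$ be a real $l$-tuple which represents $v_\eta$. By Fact~\ref{extraction} we may assume that $(u_\eta)$ is indiscernible.
Define a colouring $\chi$ of $\Pi^n$ by giving the pattern of $\eta_1, \ldots, \eta_k$ the colour $\tp(u_{\eta_1}, \ldots, u_{\eta_k})$.
Let $g : [n] \to [s]$ be as in Lemma~\ref{words}.

Let $L$ be a positive integer and $R = \{0, \ldots, L-1\}^d$. For $\rho \in R$ put
\[
h(\rho) = \sum_{i \in [d]} \rho(i) L^{d-i}.
\]
Thus $h$ orders $R$ lexicographically.
Let $h_1, \ldots, h_{s-1}$ be the functions obtained by restricting this sum to the subsets of $[d]$ of cardinality $k-1$.
Each $h_j$ takes at most $L^{k-1}$ values.
Call $\lambda : R \to \Q$ {\em admissible} if for all $\rho_1, \ldots, \rho_k \in R$ there is $j < s$ such that
$(\lambda(\rho_1), \ldots, \lambda(\rho_k))$ and $(h_j(\rho_1), \ldots, h_j(\rho_k))$ have the same order type.
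Clearly $h_1$ is admissible.

\medskip
\noindent
{\bf Claim 1.} $h$ is admissible.

\medskip
\noindent
{\em Proof of the claim.}
List $\rho_1, \ldots, \rho_k$ lexicographically. If two of them are distinct, then the first position where they differ is also the first position where
some two consecutive ones differ. So there are at most $k-1$ such positions. Take $j$ such that the sum defining $h_j$ includes all of them.
\hfill $\square$

\medskip
\noindent
For $\lambda : R \to \Q$ and $\rho \in R$, define $\eta_\lambda(\rho) \in \Q^n$ by
\[
\eta_\lambda(\rho)(i) =
\begin{cases}
h_{g(i)}(\rho) & \text{if } g(i) < s,\\
\lambda(\rho) & \text{if } g(i) = s,
\end{cases}
\]
and let $V_\lambda$ be the tuple $(v_{\eta_\lambda(\rho)} : \rho \in R)$.

\medskip
\noindent
{\bf Claim 2.} The type of $V_\lambda$ is the same for all admissible $\lambda$.

\medskip
\noindent
{\em Proof of the claim.}
The pattern of $\eta_\lambda(\rho_1), \ldots, \eta_\lambda(\rho_k)$ is $w \circ g$, where the letters of $w \in \Pi^s$ are the order types
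that $h_1, \ldots, h_{s-1}, \lambda$ induce on $\rho_1, \ldots, \rho_k$.
Only the last letter depends on $\lambda$, and by admissibility it is not a first occurrence.
By the choice of $g$, the type of $(u_{\eta_\lambda(\rho_1)}, \ldots, u_{\eta_\lambda(\rho_k)})$ does not depend on $\lambda$.
These types determine the type of the real tuple $(u_{\eta_\lambda(\rho)} : \rho \in R)$, and hence that of $V_\lambda$.
\hfill $\square$

\medskip
\noindent
Fix $\rho \in R$. If we add a rational $0 \leq \varepsilon < 1$ to the value of $h$ at $\rho$, then the induced order on $R$ is unchanged,
so the new function is admissible. This changes only the $\rho$-entry of $V_h$.
Since $g$ is surjective, different $\varepsilon$ give different entries.
By Claim~2, the $\rho$-entry of $V_h$ is not algebraic over the other entries. By Claim~2 again, the same holds in $V_{h_1}$.

Let $V$ be the set of entries of $V_{h_1}$. We have shown that $|V| = L^d$ and that $v \notin \acl(V \setminus \{v\})$ for all $v \in V$.
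Every coordinate of $\eta_{h_1}(\rho)$ takes at most $L^{k-1}$ values as $\rho$ varies.
So the tuples $a_{i,q}$ which are needed for $V$ form a real tuple $\bar{a}$ of length at most $nmL^{k-1}$.
Every $v \in V$ is algebraic over $nm$ entries of $\bar{a}$, and therefore has at most $c$ conjugates over $\bar{a}$, where $c$ does not depend on $L$.
Lemma~\ref{counting} and~(\ref{few types}) give
\[
\big\lfloor L^{k^2}/(2c) \big\rfloor \ \leq \ \gamma (2nm)^k L^{k(k-1)},
\]
which is false for large $L$. \hfill $\square$

\section{Extracting grids from pseudoplanes}\label{Pseudoplanes}

\begin{theor}\label{no pseudoplane}
Let $\Gamma$ be a graph which is interpretable in a homogeneous structure and in which every vertex has infinite degree.
Then $\Gamma$ contains $K_{\omega,\omega}$. In particular, no pseudoplane is interpretable in a homogeneous structure.
\end{theor}

\noindent
A graph is {\em sparse} if the ratio of edges to vertices in its finite subgraphs is bounded. Such a graph does not contain $K_{\omega,\omega}$, so we get:

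\begin{cor}
No sparse graph with all degrees infinite is interpretable in a homogeneous structure.
\end{cor}

\noindent
The proof of the theorem is completed in Section~\ref{proof of no pseudoplane}.
We begin with the device which raises the dimension of a grid.

\begin{defin}\label{fan}
Let $p$ be a complete type over a finite set $A$. An {\em $m$-fan for $p$} consists of a finite set $B \supseteq A$, an element $x$
and distinct realizations $y_1, \ldots, y_m$ of $p$ such that
\[
y_i \in \acl(Bx) \quad \text{and} \quad x \in \acl(By_iy_j) \quad \text{for all } i \neq j.
\]
The type $\tp(x/B)$ is the {\em centre} of the fan.
\end{defin}

\begin{prop}\label{no fans}
There is no nonempty set $\mbP$ of nonalgebraic complete types over finite sets, all in the same sort $X$,
such that every $p \in \mbP$ has, for every $m$, an $m$-fan with centre in $\mbP$.
\end{prop}

\begin{proof}
Suppose that $\mbP$ is such a set. We show by induction on $n$ that for every $p \in \mbP$ there is an $n$-grid of realizations of $p$.
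This contradicts Theorem~\ref{no grids}. For $n = 1$ it suffices that $p$ is nonalgebraic.

Assume the statement for $n$, and let $p \in \mbP$ be over $A$.
By Lemma~\ref{few arrays} there are finitely many types over $A$ of $A$-indiscernible $n$-arrays $(x_\eta, y_\eta)$ in $X \times X$.
For each of these types in which $y_0$ is algebraic over $A \cup \{x_\eta : \eta \in \Q^n\}$, count the conjugates of $y_0$ over this set.
Let $\beta$ be the sum of these numbers. Note that $\beta$ depends only on $A$, $X$ and $n$.

Now let $m > \beta + 3^n$ and take an $m$-fan $B, x, y_1, \ldots, y_m$ for $p$ with centre in $\mbP$.
By the induction hypothesis there is an $n$-grid $(x_\eta)$ of realizations of $\tp(x/B)$.
Choose $y_{i,\eta}$ such that $x_\eta y_{1,\eta} \ldots y_{m,\eta} \equiv_B x y_1 \ldots y_m$.
By Fact~\ref{extraction} we may assume that the array $(x_\eta, y_{1,\eta}, \ldots, y_{m,\eta})$ is $B$-indiscernible.
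Let $D = A \cup \{x_\eta : \eta \in \Q^n\}$.

\medskip
\noindent
{\bf Claim.} There is $i \in [m]$ such that the elements $y_{i,\eta}$, $\eta \in \Q^n$, are pairwise distinct and lie outside $\acl(D)$.

\medskip
\noindent
{\em Proof of the claim.}
If the arrays $(x_\eta, y_{i,\eta})$ and $(x_\eta, y_{j,\eta})$ have the same type over $A$, then $y_{i,0} \equiv_D y_{j,0}$.
As $y_{1,0}, \ldots, y_{m,0}$ are distinct, at most $\beta$ of them belong to $\acl(D)$.
Translations of $\Q^n$ preserve patterns, so $y_{i,0} \notin \acl(D)$ implies that $y_{i,\eta} \notin \acl(D)$ for all $\eta$.

Next, fix the pattern of a pair $\eta \neq \zeta$. Suppose that $y_{i,\eta} = y_{i,\zeta}$ and $y_{j,\eta} = y_{j,\zeta}$, where $i \neq j$.
For $0 < t < \omega$ let $\xi_t = t(\zeta - \eta)$. The pair $0, \xi_t$ has the fixed pattern, so $y_{i,\xi_t} = y_{i,0}$ and $y_{j,\xi_t} = y_{j,0}$.
Then the infinitely many elements $x_{\xi_t}$ all belong to $\acl(B y_{i,0} y_{j,0})$, which contradicts Fact~\ref{basic}~(ii).
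Hence each pattern gives a repetition for at most one $i$. There are fewer than $3^n$ such patterns, so some $i$ remains.
\hfill $\square$

\medskip
\noindent
Fix $i$ as in the claim and let $Y = \{y_{i,\eta} : \eta \in \Q^n\}$.
By repeated use of Fact~\ref{basic}~(iii) there are automorphisms $\sigma_q$, $q \in \Q$, which fix $D$ pointwise and make the sets $\sigma_q(Y)$ pairwise disjoint.
The elements $\sigma_q(y_{i,\eta})$, for $(\eta,q) \in \Q^{n+1}$, are distinct realizations of $p$, and
\[
\sigma_q(y_{i,\eta}) \in \acl(x_\eta, \sigma_q(B)).
\]
Since $(x_\eta)$ is an $n$-grid, they form an $(n+1)$-grid.
\end{proof}

\noindent
It remains to find fans in a pseudoplane. From here on only $\omega$-categoricity is used.
Call a pair $(a,b)$ {\em free over $A$} if $a \notin \acl(Ab)$ and $b \notin \acl(Aa)$.
For a pair $e = (a,b)$, let $\Gamma(e/A)$ be the bipartite graph whose edges are the conjugates of $e$ over $A$.
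The following reduction is standard; compare \cite[Section~7]{EHN}.

\begin{lem}\label{reduction}
Let $\Gamma$ be a graph, definable in $\mcM\meq$ over a finite set $A_0$, which has all degrees infinite and omits $K_{t,t}$ for some $t < \omega$.
Then there is a pair $e$, free over $A_0$, such that $\Gamma(e/A_0)$ is a pseudoplane.
\end{lem}

\begin{proof}
Choose a path $w_0, w_1, \ldots$ in $\Gamma$ with $w_{i+1} \notin \acl(A_0 w_0 \ldots w_i)$.
If none of its edges were free over $A_0$, then $w_0, \ldots, w_n \in \acl(A_0w_n)$ for all $n$, contradicting Fact~\ref{basic}~(ii).
So some edge $(a,b)$ is free over $A_0$.

Let $b^* \ni b$ be a maximal set of vertices which have infinitely many common neighbours in $\Gamma(ab/A_0)$.
Then $|b^*| < t$, so $b^*$ can be regarded as an imaginary. Let $a' \notin \acl(A_0b^*)$ be a common neighbour.
As $b \in \acl(b^*)$ and $b \notin \acl(A_0a')$, the pair $(a',b^*)$ is free over $A_0$.
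By maximality, two distinct conjugates of $b^*$ have finitely many common neighbours in $\Gamma' = \Gamma(a'b^*/A_0)$.
Their number is bounded by Fact~\ref{basic}~(ii), so $\Gamma'$ omits some $K_{t',t'}$.

Repeat the construction in $\Gamma'$ with the sides exchanged. This gives a free pair $e = (a^*, b')$, where $a^* \ni a'$ is a finite set and $b' \equiv_{A_0} b^*$,
such that two distinct conjugates of $a^*$ have finitely many common neighbours in $\Gamma(e/A_0)$.
A common neighbour of two distinct conjugates of $b'$ is a set of common $\Gamma'$-neighbours of them, so there are finitely many of these too.
\end{proof}

\begin{lem}\label{paths}
Let $A$ be finite and suppose that $e$ is free over $A$ and $\Gamma(e/A)$ is a pseudoplane.
Then there are $s \geq 2$ and a path $w_0, \ldots, w_{s+1}$ in $\Gamma(e/A)$ such that:
\begin{itemize}
\item[(a)] No $w_i$ is algebraic over $A \cup \{w_j : j < i\}$ or over $A \cup \{w_j : j > i\}$.
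\item[(b)] $w_{i-1}$ and $w_{i+1}$ are conjugate over $\acl(Aw_i)$ for every inner vertex $w_i$.
\item[(c)] $(w_s, w_{s+1})$ is free over $Aw_0$, and $w_0, \ldots, w_{s-1} \in \acl(Aw_0w_s)$.
\end{itemize}
\end{lem}

\begin{proof}
We first construct arbitrarily long paths which satisfy (a) and (b). A single edge is such a path.
Suppose that $w_0, \ldots, w_n$ is one. Let $r$ be greater than the number of vertices which are algebraic over $A$ and any $n+1$ given vertices.
Build a finite tree $T$ of conjugates of $(w_{n-1}, \ldots, w_0)$ over $\acl(Aw_n)$ as follows:
choose $r$ values for the first entry, for each of these choose $r$ values for the second entry, and so on.
This is possible because $w_i \notin \acl(Aw_{i+1} \ldots w_n)$.

Let $w_{n+1}$ be a conjugate of $w_{n-1}$ over $\acl(Aw_n)$ which is not algebraic over $A$, $w_n$ and the vertices in $T$.
By the choice of $r$ we can select a branch $(w'_{n-1}, \ldots, w'_0)$ of $T$, one entry at a time, such that
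$w'_i \notin \acl(Aw'_{i+1} \ldots w'_{n-1}w_nw_{n+1})$ for all $i < n$.
Also $w_n \notin \acl(Aw_{n+1})$, since all edges are free over $A$.
So $w'_0, \ldots, w'_{n-1}, w_n, w_{n+1}$ satisfies (a) and (b).

Now take such a path $w_0, \ldots, w_n$ which is too long to be contained in $\acl(Aw_0w_n)$; this is possible by Fact~\ref{basic}~(ii).
Then there is a least $s < n$ such that $w_s \notin \acl(Aw_0w_{s+1})$. As the graph is a pseudoplane we have $w_1 \in \acl(Aw_0w_2)$, so $s \geq 2$.
The path $w_0, \ldots, w_{s+1}$ still satisfies (a) and (b), and (c) follows from (a) and the minimality of $s$.
\end{proof}

\subsection{Proof of Theorem~\ref{no pseudoplane}}\label{proof of no pseudoplane}

Suppose that $\Gamma$ does not contain $K_{\omega,\omega}$. As $\mcM$ is $\omega$-saturated, $\Gamma$ omits some $K_{t,t}$.
By Lemma~\ref{reduction} there are a finite set $A_0$ and a pair $e_0$, free over $A_0$, such that $\Gamma(e_0/A_0)$ is a pseudoplane.
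We may assume that its two sides are disjoint subsets of one sort. We call their members {\em points} and {\em lines}, and we call the edges {\em flags}.
All parameter sets below are finite and contain $A_0$. We have:
\begin{equation}\label{two neighbours}
\text{every vertex is algebraic over $A_0$ and any two of its neighbours.}
\end{equation}

Let $e = (a,b)$ be a flag which is free over $A$, where $a$ is the point.
Say that $(e,A)$ {\em can be improved at the point} if there are $B \supseteq A$ and $b' \in \acl(Ba)$ such that
$e$ is free over $B$ and $ab' \equiv_A ab$. Improvement {\em at the line} is defined symmetrically.
In each of two cases we contradict Proposition~\ref{no fans}.

\medskip
\noindent
{\em Case 1. Every such $(e,A)$ can be improved both at the point and at the line.}

\medskip
\noindent
Let $\mbP$ consist of all types $\tp(a/A)$ and $\tp(b/A)$ where $(a,b)$ is a flag which is free over $A$.
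Given such a flag and $m$, improve $m$ times at the point. We get $A = B_0 \subseteq \ldots \subseteq B_m$ and lines $y_1, \ldots, y_m$
such that $(a,b)$ is free over $B_m$, $y_i \in \acl(B_ia)$ and $ay_i \equiv_{B_{i-1}} ab$.
Since $y_i \notin \acl(B_{i-1}a)$, the lines $y_i$ are distinct.
By~(\ref{two neighbours}), $a \in \acl(B_my_iy_j)$ if $i \neq j$.
So we have an $m$-fan for $\tp(b/A)$ with centre $\tp(a/B_m) \in \mbP$.
Symmetrically, $\tp(a/A)$ has an $m$-fan with centre in $\mbP$. This contradicts Proposition~\ref{no fans}.

\medskip
\noindent
{\em Case 2. Some $(e_1,A_1)$ cannot be improved at one of its ends, say at the line.}

\medskip
\noindent
Replace $e_0$ and $A_0$ by $e_1$ and $A_1$. Then~(\ref{two neighbours}) still holds. In addition, for every $B$,
every line $l$ and all points $x$ and $y$ on $l$,
\begin{equation}\label{no improvement}
\text{if } x \in \acl(Bl) \text{ and } y \notin \acl(Bl), \text{ then } l \in \acl(By).
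\end{equation}
Indeed, otherwise $B$ and $x$ would improve the flag $(y,l)$ at the line, and $(y,l)$ is conjugate to $e_0$ over $A_0$.

\medskip
\noindent
{\bf Claim.} Let the flag $(a,b)$ be free over $A$. Then there are $B \supseteq A$, a line $l$ through $a$ and a point $y \equiv_A a$ on $l$ such that
\begin{itemize}
\item[(i)] $(a,b)$ is free over $B$ and $y \in \acl(Ba)$,
\item[(ii)] $l$ and $b$ are conjugate over $\acl(Aa)$,
\item[(iii)] $y \notin \acl(Aabl)$, and
\item[(iv)] $a \in \acl(A_0by)$.
\end{itemize}

\medskip
\noindent
{\em Proof of the claim.}
Apply Lemma~\ref{paths} to $(a,b)$ and $A$, and let $B = Aw_0$.
If $w_s$ were a line, then part~(c) of that lemma would contradict~(\ref{no improvement}) for the points $w_{s-1}$ and $w_{s+1}$.
So $w_s$ is a point, and after conjugating over $A$ we have $(w_s,w_{s+1}) = (a,b)$.
Let $l = w_{s-1}$ and $y = w_{s-2}$. Then (i)--(iii) hold by the lemma.
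As $l \neq b$, (\ref{two neighbours}) gives $a \in \acl(A_0bl)$, while $y \notin \acl(A_0bl)$.
By~(\ref{no improvement}) for the set $A_0b$ we get $l \in \acl(A_0by)$, and (iv) follows.
\hfill $\square$

\medskip
\noindent
Let $\mbP$ consist of all types $\tp(a/A)$ where $a$ is the point of a flag $(a,b)$ which is free over $A$.
Given such a flag and $m$, apply the claim $m$ times. We get $A = B_0 \subseteq \ldots \subseteq B_m$, lines $l_i$ and points $y_i \equiv_A a$,
where $B_i, l_i, y_i$ satisfy the claim over $B_{i-1}$.

Let $i < j$. By~(i), $y_i \in \acl(B_{j-1}a)$. By~(iv), $a \in \acl(A_0y_ib)$, so~(ii) for the index $j$ gives
\[
a \in \acl(A_0y_il_j).
\]
By~(iii), $y_j \notin \acl(A_0y_il_j)$, and in particular $y_j \neq y_i$.
Now~(\ref{no improvement}), for the set $A_0y_i$ and the line $l_j$, gives $l_j \in \acl(A_0y_iy_j)$. Therefore $a \in \acl(A_0y_iy_j)$.
So $B_m, a, y_1, \ldots, y_m$ is an $m$-fan for $\tp(a/A)$ with centre $\tp(a/B_m) \in \mbP$.
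This contradicts Proposition~\ref{no fans} and completes the proof. \hfill $\square$

\section{Dependence in rosy structures}\label{Rosy}

\noindent
In this section $\mcN$ is an infinite structure which is interpretable in $\mcM$, and types, $\acl$, $\ind$ and $\rk$ refer to $Th(\mcN\meq)$.

\begin{theor}\label{rosy}
Suppose that $\mcN$ is rosy and interpretable in a homogeneous structure.
\begin{itemize}
\item[(i)] Every complete type $p$ over $\es$ has finite rank, and this rank is strictly less than the number of complete types over $\es$ which extend $p(x) \cup p(y)$.
\item[(ii)] If $a \notin \acl(C)$, then $\acl(Ca)$ contains an element of rank 1 over $C$.
\item[(iii)] $A \ind_C B$ if and only if $\acl(AC) \cap \acl(BC) = \acl(C)$.
\item[(iv)] If $A \nind_C B$, then $a \nind_C b$ for some $a \in A$ and $b \in B$.
\end{itemize}
\end{theor}

\begin{cor}\label{simple}
Every simple structure which is interpretable in a homogeneous structure is supersimple and 1-based and has trivial dependence.
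Its SU-rank is less than the number of its 2-types over $\es$.
\end{cor}

\noindent
The structure $\mcN$ is $\omega$-categorical, so Fact~\ref{basic} holds for it.
Lemma~\ref{few arrays} holds for $\mcN\meq$, because an indiscernible array in $\mcN\meq$ keeps its type if we extract from it in $\mcM\meq$,
with the parameters of the interpretation added to the base.
Theorem~\ref{no grids} holds for $\mcN\meq$, because a grid in $\mcN\meq$ is a grid in $\mcM\meq$.

In the following lemmas $\mcN$ is rosy. For homogeneous $\mcN$ the first one is due to Onshuus and Simon \cite{OS} and, in the simple case, to \cite{BFM}.

\begin{lem}\label{finite rank}
Every type has finite rank. If $\mcN$ is simple, then every type has finite SU-rank.
\end{lem}

\begin{proof}
Call the family of local ranks of a type its {\em profile}.
Let $q$ be a complete type over $B$, let $(a_i : i \leq \omega)$ be a $B$-indiscernible and $B$-independent sequence in $q$, and let $I = (a_i : i < \omega)$.
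Then $a_\omega \ind_B I$, and $a_\omega \ind_I B$ by finite satisfiability. So $q$ has the same profile as $\tp(a_\omega/I)$.
By Lemma~\ref{few arrays}, only finitely many profiles occur in each sort. The types in a thorn-forking chain have distinct profiles,
so the length of such chains is bounded. If $\mcN$ is simple, use forking and the ranks $D(\cdot,\varphi,l)$ \cite{Kim} in the same way.
\end{proof}

\noindent
In the next three lemmas $C$ is finite, and we omit it from the notation in the proofs.
The first of them composes instances of dependence, much as in the proof of \cite[Theorem~4.2]{Kop18}.

\begin{lem}\label{rank one}
If $\rk(x/C) = \rk(y/C) = 1$ and $y \in \acl(Cxz) \setminus \acl(Cz)$, then $y \in \acl(Cx)$.
\end{lem}

\begin{proof}
Suppose that $y \notin \acl(x)$. Then $x$, $y$ and $z$ are pairwise independent, and $x$ and $y$ are interalgebraic over $z$.
Let $n$ be even and put $x_0 = z_0 = x$. For $i = 1, \ldots, n$ choose $x_i$ and $z_i$ such that $(x_{i-1},x_i,z_i)$ is conjugate to $(x,y,z)$ if $i$ is odd
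and to $(y,x,z)$ if $i$ is even, and such that
\[
x_iz_i \ind_{x_{i-1}} z_0 \ldots z_{i-1}.
\]
By transitivity, each of $x_i$ and $z_i$ is independent from $z_0 \ldots z_{i-1}$. So $z_0, \ldots, z_n$ are independent.
Since $x_i \in \acl(z_0 \ldots z_i) \setminus \acl(z_0 \ldots z_{i-1})$, it follows that $x_i \notin \acl(z_j : j \neq i)$.
But $x_i$ and $x_n$ are interalgebraic over $z_{i+1} \ldots z_n$.
Hence $x_n$ is algebraic over $z_0, \ldots, z_n$ and not over any proper subtuple.

For $i = 0, \ldots, n$ in turn, replace $z_i$ by elements $z_{i,q}$, $q \in \Q$, which are conjugate to $z_i$, and independent, over all the other $z$'s present at that stage.
We get an independent family in which every tuple $\bar{z}_\eta = (z_{0,\eta(0)}, \ldots, z_{n,\eta(n)})$ is conjugate to $(z_0, \ldots, z_n)$.
Choose $v_\eta$ with $v_\eta\bar{z}_\eta \equiv x_nz_0 \ldots z_n$.
If $v_\eta = v_\zeta$, then by independence $v_\eta$ is algebraic over the common entries of $\bar{z}_\eta$ and $\bar{z}_\zeta$, so $\eta = \zeta$.
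Thus the sort of $x$ contains an $(n+1)$-grid for every even $n$, which contradicts Theorem~\ref{no grids}.
\end{proof}

\noindent
The next two lemmas follow the route to coordinatization taken in \cite{CHL} and \cite{OS}.
Lemma~\ref{rank one} replaces the classification of sets of rank~1 which is used there.

\begin{lem}\label{quotient}
If $b \notin \acl(C)$, then there are $c$ and $d$ such that $b \ind_C c$, $d \in \acl(Cbc)$ and $\rk(d/Cc) = 1$.
\end{lem}

\begin{proof}
Choose $B$ with $\rk(b/B) = \rk(b) - 1$. Then $\tp(b/B)$ implies a disjunction of formulas which thorn-divide over $\es$.
By extension we may enlarge $B$, without changing the rank, so that it contains their parameters.
Then $b$ satisfies a formula $\varphi(x,d)$, with $d$ from $B$, which strongly divides over some $c$.
After conjugating $c$ over $d$ we have $b \ind_d c$, so $\rk(b/cd) \geq \rk(b) - 1$. Also $d \in \acl(bc) \setminus \acl(c)$. Hence
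\[
\rk(b) \ \geq \ \rk(b/c) \ = \ \rk(b/cd) + \rk(d/c) \ \geq \ \rk(b) - 1 + \rk(d/c) \ \geq \ \rk(b),
\]
and equality holds throughout.
\end{proof}

\begin{lem}\label{gluing}
If $b \ind_C c$, $d \in \acl(Cbc)$ and $\rk(d/Cc) = 1$, then $\acl(Cb) \cap \acl(Ccd)$ contains an element of rank 1 over $C$.
\end{lem}

\begin{proof}
For conjugates $c'd'$ and $c''d''$ of $cd$, let $R(c'd',c''d'')$ mean that $d'$ and $d''$ are nonalgebraic and interalgebraic over $c'c''$.
The transitive closure of $R$ is an invariant, and hence definable, equivalence relation $E$. Let $e \in \dcl(cd)$ be the $E$-class of $cd$.

\medskip
\noindent
{\bf Claim 1.} $e \in \acl(b)$.

\medskip
\noindent
{\em Proof of the claim.}
Let $r = \rk(b)$, let $c_0d_0, \ldots, c_rd_r$ be conjugates of $cd$ over $b$ which are independent over $b$, and let $\bar{c} = c_0 \ldots c_r$.
Then $b, c_0, \ldots, c_r$ are independent, so $\rk(d_i/\bar{c}) = 1$ for all $i$, while $\rk(d_0 \ldots d_r/\bar{c}) \leq r$.
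Hence some $d_i$ is algebraic over $\bar{c}$ and the other $d$'s. Applying Lemma~\ref{rank one} over $\bar{c}$ to a minimal set of other $d$'s with this property,
we find $j \neq i$ with $d_i \in \acl(\bar{c}d_j)$. The remaining $c$'s are independent from $bc_ic_j$, so $R(c_id_i,c_jd_j)$ holds.
The common $E$-class belongs to $\acl(c_id_i) \cap \acl(c_jd_j) \subseteq \acl(b)$. As $cd \equiv_b c_id_i$, the claim follows.
\hfill $\square$

\medskip
\noindent
{\bf Claim 2.} If $E(cd,cd')$, then $d' \in \acl(cd)$.

\medskip
\noindent
{\em Proof of the claim.}
Let $u_t = c^td^t$, $t \leq l$, be an $R$-path from $cd$ to $cd'$.
Above we had $R(c_jd_j,c_id_i)$ and $c_j \ind c_id_i$. So by conjugation and extension there is $u^* = c^*d^*$ with $R(u^*,u_0)$ and $c^* \ind u_0 \ldots u_l$.
Suppose that $R(u^*,u_t)$ and $t < l$. Then $d^*$, $d^t$ and $d^{t+1}$ are interalgebraic over $c^*c^tc^{t+1}$.
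They are nonalgebraic over this set, because $d^t \notin \acl(c^tc^{t+1})$ and $c^* \ind u_tu_{t+1}$.
Lemma~\ref{rank one} over $c^*c^{t+1}$, with $z = c^t$, gives $R(u^*,u_{t+1})$.
By induction $R(u^*,cd')$ holds, so $d' \in \acl(cc^*d) \setminus \acl(cc^*)$. Now apply Lemma~\ref{rank one} over $c$, with $z = c^*$.
\hfill $\square$

\medskip
\noindent
There are infinitely many $d' \equiv_c d$, and by Claim~2 every $E$-class contains only finitely many of the pairs $cd'$. So $e \notin \acl(c)$.
By Claim~1, $e \ind c$, and therefore $1 \leq \rk(e) = \rk(e/c) \leq \rk(d/c) = 1$.
\end{proof}

\subsection{Proofs of Theorem~\ref{rosy} and Corollary~\ref{simple}}

By Lemma~\ref{finite rank}, every finite tuple is independent from $C$ over a finite subset of $C$.
Together with finite character, this reduces (ii)--(iv) to the case where all sets are finite.

Part~(ii) follows from Lemmas~\ref{quotient} and~\ref{gluing}. If $\rk(a/C) = r$, then repeated use of~(ii) gives
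$e_1, \ldots, e_r \in \acl(Ca)$ with $\rk(e_i/Ce_{<i}) = 1$ for all $i$ and $a \in \acl(Ce_{\leq r})$.
Call such a sequence an {\em analysis} of $a$ over $C$.

(i) Let $a$ realize $p$ and let $e_1, \ldots, e_r$ be an analysis of $a$ over $\es$.
For $0 \leq i \leq r$ choose $a_i$ which is conjugate to $a$, and independent from $a$, over $e_{\leq i}$.
As $e_{\leq i} \subseteq \acl(a_i)$, we get $\rk(a/a_i) = \rk(a/e_{\leq i}) = r - i$. So the $r+1$ pairs $(a,a_i)$ have distinct types.

(iii) One direction holds by Fact~\ref{thorn}. Suppose that $a \nind_C b$, and let $e_1, \ldots, e_r$ be an analysis of $a$ over $C$.
Let $i$ be least such that $b \nind_C e_{\leq i}$. Then $b \ind_C e_{<i}$ and $e_i \in \acl(Cbe_{<i})$.
By Lemma~\ref{gluing}, $\acl(Ca) \cap \acl(Cb)$ contains an element of rank~1 over $C$.

(iv) By symmetry and induction it suffices to show that $a \nind_C bb'$ implies $a \nind_C b$ or $a \nind_C b'$.
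By the previous paragraph there is $e \in \acl(Ca) \cap \acl(Cbb')$ with $\rk(e/C) = 1$. We are done if $e \in \acl(Cb) \cup \acl(Cb')$, so suppose not.
Let $f_1, \ldots, f_r$ be an analysis of $b$ over $C$, and let $i$ be least such that $e \in \acl(Cb'f_{\leq i})$.
Then $i \geq 1$, and both $e$ and $f_i$ have rank~1 over $Cf_{<i}$.
Lemma~\ref{rank one}, with $z = b'$, gives $e \in \acl(Cf_{\leq i}) \subseteq \acl(Cb)$, a contradiction.

Finally, if $\mcN$ is simple, then it is supersimple by Lemma~\ref{finite rank}, so forking and thorn-forking coincide.
Thus Corollary~\ref{simple} follows from (i), (iii) and (iv). \hfill $\square$

\begin{rem}\label{lattice}
It follows that $\mcN$ is rosy if and only if its lattice of algebraically closed sets, imaginaries included, is distributive.
Suppose that $\mcN$ is rosy, let $A, B_1, B_2$ be closed and let $C = \acl((A \cap B_1) \cup (A \cap B_2))$.
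By~(iii) and monotonicity, $A \ind_C B_i$ for $i = 1,2$. By~(iv), $A \ind_C B_1B_2$, so $A \cap \acl(B_1B_2) = C$.
Conversely, if the lattice is modular, then algebraic independence is a strict independence relation, and this implies rosiness \cite{Adl}.
\end{rem}

\noindent
The proof of Lemma~\ref{rank one} also has a consequence which does not involve rosiness.

\begin{cor}\label{pregeometry}
Let $\mcN$ be any structure which is interpretable in a homogeneous structure. If algebraic closure has the exchange property on the real elements of $\mcN$,
then it is trivial: if $y$ and $B \neq \es$ are real and $y \in \acl(B)$, then $y \in \acl(x)$ for some $x \in B$.
\end{cor}

\begin{proof}
Use the dimension of the pregeometry in place of $\rk$, for real tuples only. The corresponding independence is symmetric, monotone and transitive.
It has the extension property, since the elements of a basis can be chosen one at a time outside any given small closed set.
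So the proof of Lemma~\ref{rank one} applies. Use it with $B$ minimal, $x \in B$ and $z = B \setminus \{x\}$.
\end{proof}

\section{Examples}\label{Examples}

\subsection{The bounds}
Consider $r-1$ nested equivalence relations, such that the coarsest has infinitely many classes, every class splits into infinitely many classes of the next relation,
and the finest classes are infinite. This structure is homogeneous and stable, and it has rank $r$ and exactly $r+1$ 2-types.
So the bound in Theorem~\ref{rosy}~(i) is optimal.
The number $n$ in Theorem~\ref{no grids} must depend on the sort, since the sort of real $r$-tuples always contains an $r$-grid.

\subsection{The hypotheses}
Homogeneity cannot be weakened to $\omega$-categoricity, even for stable structures.
An infinite vector space over a finite field contains grids of all dimensions, given by sums of basis vectors, and its dependence is not trivial.
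Hrushovski \cite{Hru} constructed an $\omega$-categorical stable pseudoplane.

In Theorem~\ref{no pseudoplane} it is not enough that every edge has one end of infinite degree.
The incidence graph between the elements and the 2-element subsets of a pure set has this property and omits $K_{2,2}$.

\subsection{A homogeneous structure which is not rosy}
Take the Fra\"{i}ss\'{e} limit of the finite structures that consist of ``objects'' and ``parameters'', with an equivalence relation $E_p$ on the objects for every parameter $p$.
It is ternary. Specifying the $E_p$-class of an object for more and more $p$ gives an infinite thorn-forking chain,
so by Lemma~\ref{finite rank} this structure is not rosy.
Thus homogeneity alone does not give finite rank, and Theorem~\ref{no pseudoplane} covers structures to which Theorem~\ref{rosy} does not apply.

\section{Problems}\label{Problems}

\noindent
The arguments above do not settle the following questions.

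\begin{enumerate}
\item Is there, for every homogeneous $\mcM$, a number $m$ such that every real element which is algebraic over a set $A \subseteq M$
is algebraic over at most $m$ elements of $A$?

\item If $\mcM$ is homogeneous and NSOP$_1$, does Kim-independence over models coincide with algebraic independence in $\mcM\meq$?
(An extension of Koponen's conjecture to NSOP$_1$ theories is proposed in \cite{BFM}.)

\item What is the least $n$ for which Theorem~\ref{no grids} holds, in terms of the vocabulary and the sort? The proof only gives a bound of Graham--Rothschild type.
\end{enumerate}

\end{document}
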